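\documentclass[11pt,envcountsect,envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}

\newcommand{\heading}[1]{\medskip\par\noindent{\bf #1}}
\def\Aut{{\rm Aut}}
\def\ad{\mathop{\rm ad}}
\def\rcover{\textsc{RegularCover}}
\def\cNP{\hbox{\rm\sffamily NP}}
\def\cP{\hbox{\rm\sffamily P}}
\def\F{\mathbb{F}_5}
\def\Z{\mathbb{Z}}
\def\p{\mathfrak{p}}
\def\calS{{\cal S}}

\title{Hardness of Regular Covers of a Fixed Graph\\
with Applications to Cayley Graphs of Bounded Valency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
A graph $G$ \emph{regularly covers} a graph $H$ if $H$ is the quotient of $G$ by a semiregular
subgroup of $\Aut(G)$. When $H$ is fixed, $G$ has bounded degree, so Luks's algorithm computes
$\Aut(G)$ in polynomial time. When $G$ is moreover planar, Fiala, Klav\'ik, Kratochv\'il and Nedela
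decide regular covering in polynomial time. We show that for general $G$ this is impossible, unless the
Exponential Time Hypothesis (ETH) fails.

\hskip 0.5cm One vertex in $H$ suffices. For every sufficiently large constant $d$ and every
$\varepsilon>0$, ETH rules out recognizing \emph{Cayley graphs of valency $d$} on $n$ vertices in time
$\exp((\log n)^{4/3-\varepsilon})$. Under ETH this problem is therefore neither in \cP\ nor
\cNP-complete. We construct a graph that prescribes only a part of the structure constants of a
nilpotent Lie algebra. Its regular groups fill in the rest, and the Jacobi identity turns this into
solving quadratic matrix equations.
\end{abstract}

\section{Introduction}

A covering maps a large graph $G$ onto a small graph $H$ so that the surroundings of each vertex are
copied faithfully. The covering is \emph{regular} when its fibers are the orbits of a group acting
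freely on $G$. In that case $G$ can be rebuilt from $H$ and a few group elements, which is why regular
covers are the standard way to write down large symmetric graphs~\cite{GT}. The basic example is a
Cayley graph, for which $H$ has a single vertex.

This paper is about the reverse direction. We are given $G$ and we know $H$, and we have to find out
whether a suitable group exists.

\subsection{Complexity Aspects}

Fiala, Klav\'ik, Kratochv\'il and Nedela~\cite{FKKN14} began the systematic study of the problem \rcover,
which asks whether a connected graph $G$ regularly covers a connected graph $H$. We fix the target.

\begin{center}
\begin{tabular}{rp{9cm}}
{\bf Problem:\enspace}&$H$-\rcover\\
{\bf Input:\enspace}&A connected graph $G$.\\
{\bf Output:\enspace}&Is $G$ a regular cover of $H$?
\end{tabular}
\end{center}

\heading{Fixed Targets.} Abello, Fellows and Stillwell~\cite{AFS} asked in 1991 whether this problem is
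\cNP-hard for some $H$; see also~\cite{FKKN16}. For planar $G$, the algorithm of~\cite{FKKN14} needs time
$2^{e(H)/2}$ times a polynomial, where $e(H)$ is the number of edges of $H$. So it is polynomial for
every fixed $H$. Ordinary covering of small fixed graphs is \cNP-complete even for planar inputs, and
this contrast led the authors of~\cite{FKKN14} to suggest that regularity makes covering easier.
Lubiw's theorem~\cite{Lubiw} that fixed-point-free involutions are \cNP-hard to find does not apply
here, since its quotients are large and not prescribed.

\heading{Relations to Cayley Graphs.} Polynomial-time recognition is known for circulant
graphs~\cite{EP} and for Cayley graphs of some other abelian groups~\cite{NP,Ryabov}. It is also known
when the edges are already colored by the generators~\cite{BFGMR}. The follow-up paper~\cite{FKKN16}
records that no hardness result was known for Cayley graph recognition, even without a bound on the
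valency. A transitive permutation group can have exponentially many conjugacy classes of regular
subgroups~\cite{EMP}, but this alone gives no lower bound for graphs.

\heading{Relations to Graph Isomorphism.} The paper~\cite{FKKN14} concentrates on classes in which
isomorphism can be tested efficiently, and its guiding question is how far this carries over to regular
covers. A cover of a fixed graph has bounded degree. For such graphs, isomorphism and generators of the
automorphism group are computable in polynomial time by Luks's theorem~\cite{Luks}. So a fixed target
isolates the search for the semiregular subgroup from all difficulties of graph isomorphism.

\subsection{Our Results}

Let $H_d$ be the graph with one vertex, $\lfloor d/2\rfloor$ loops and, for odd $d$, one standalone
half-edge. Our main result is the following reduction.

\begin{theorem}\label{thm:main}
Fix $d\ge 300\,000$. Given a 3-CNF formula with $\mu$ clauses, we can construct in time
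$2^{\mu^{3/4+o(1)}}$ a connected simple $d$-regular graph $G$ for which the following are equivalent:
\begin{enumerate}
\item[(a)] The formula is satisfiable.
\item[(b)] The graph $G$ is a Cayley graph.
\item[(c)] The graph $G$ regularly covers $H_d$.
\end{enumerate}
\end{theorem}

The Exponential Time Hypothesis (ETH) implies that satisfiability of such formulas cannot be decided in
time $2^{o(\mu)}$~\cite{IPZ}. This gives:

\begin{corollary}\label{cor:eth}
Assume ETH, and let $d\ge300\,000$ and $\varepsilon>0$. For $d$-regular graphs on $n$ vertices, neither
Cayley graph recognition nor $H_d$-\rcover\ can be solved in time $\exp(O((\log n)^{4/3-\varepsilon}))$.
This holds even for vertex-transitive inputs given together with generators of their automorphism
groups.
\end{corollary}

So Luks's theorem does not extend to Cayley graph recognition. The algorithm of~\cite{FKKN14} does not
extend to graphs of bounded degree, not even with running time $n^{f(H)}$ for an arbitrary function $f$.
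Regularity can also make covering strictly harder: for even $d$, \emph{every} $d$-regular graph is an
ordinary cover of $H_d$, by Petersen's 2-factor theorem.

A simple counting argument shows that no fixed target gives an \cNP-hard problem under ETH. We thus get
the following answer to the question of Abello, Fellows and Stillwell.

\begin{corollary}\label{cor:intermediate}
Assume ETH. The problem $H$-\rcover\ is not \cNP-hard for any $H$, but there is a simple planar graph $H$
for which it is not in \cP. Recognition of Cayley graphs of any fixed valency $d\ge300\,000$ is neither in
\cP\ nor \cNP-complete.
\end{corollary}

\heading{Our Approach.} Different groups can share a Cayley graph. A familiar example is given by
lamplighter groups, whose graph can forget the multiplication of the lamps~\cite{Dyubina}. We let the
graph forget the commutators of generators that lie far apart along a long cycle. The groups involved
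resemble P.~Hall's central extensions of wreath products~\cite{Hall}, and the forgetting uses the sliding
windows of the Praeger--Xu graphs~\cite{PX}. In this way a graph of constant valency with $2^{O(\ell)}$
vertices hides many more than $\ell$ bits. The main difficulty is to impose nonlinear conditions on
these bits without increasing the valency. We obtain them from a single Jacobi identity between modules
of coprime periods.

\heading{Structure.} Section~\ref{sec:prelim} collects the tools and outlines the reduction.
Section~\ref{sec:matrices} encodes formulas by matrix equations, and Section~\ref{sec:digraph} turns these
into a colored digraph. Sections~\ref{sec:complete} and~\ref{sec:sound} prove the two directions of the
correspondence. Section~\ref{sec:main} removes the colors and proves the results above.

\section{Definitions and Preliminaries}\label{sec:prelim}

Intervals such as $[a,b)$ consist of integers, or of their residues. All matrices and vector spaces are
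over $\F$, and indices start from zero.

\subsection{Coverings and Cayley Graphs}

A subgroup $\Gamma\le\Aut(G)$ is \emph{semiregular} if only the identity fixes a vertex, and
\emph{regular} if it is also transitive. The vertices and half-edges of the quotient $G/\Gamma$ are the
orbits of $\Gamma$. An edge reversed by an element of $\Gamma$ gives a standalone half-edge. The graph $G$
\emph{regularly covers} $H$ if $H\cong G/\Gamma$ for some semiregular $\Gamma$.

A graph is a Cayley graph if and only if it has a regular group of automorphisms~\cite{Sabidussi}. The
same holds for arc-colored digraphs, whose automorphisms are required to preserve each color. If $\Gamma$
is regular and $v_0$ is a vertex, we identify $g\in\Gamma$ with $g(v_0)$. Then $\Gamma$ acts by left
multiplication, and the arcs of each color are right multiplications by the out-neighbors of $v_0$ in
this color.

\subsection{Groups and Lie Algebras}

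We use three standard facts; see~\cite{Khukhro}.

\heading{The Associated Lie Ring.} The direct sum of the factors of the lower central series of a group is
a Lie ring under commutation. It is generated by the first factor.

\heading{Coprime Action.} Let a 2-group act on a finite 5-group $\Pi$. Then its number of fixed points in
$\Pi$ is the product of its numbers of fixed points in the factors of the lower central series.

\heading{The Lazard Correspondence.} A Lie ring of 5-power order and class at most 4 becomes a group under
the Baker--Campbell--Hausdorff product $u*v=u+v+\frac12[u,v]+\cdots$, and every finite 5-group of class at
most 4 arises in this way. The correspondence preserves the class, the subobjects and the homomorphisms.
Powers correspond to multiples, and conjugation by $u$ is $\exp(\ad u)$.

\subsection{Why Fixed Targets Are Not \cNP-hard}

Hardness refers to polynomial-time many-one reductions. The next lemma only combines known results. It
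explains why our reduction takes superpolynomial time.

\begin{lemma}\label{lem:sparse}
If $H$-\rcover\ for a fixed $H$, or recognition of connected Cayley graphs of a fixed valency, is
\cNP-hard, then every problem in \cNP\ is solvable in quasipolynomial time.
\end{lemma}

\begin{proof}
A $k$-fold regular cover of $H$ is determined by a group of order $k$ and one of its elements for each
half-edge of $H$~\cite{GT}. There are $k^{O(\log^2k)}$ groups of order $k$~\cite{Pyber}. So in both problems
there are $\exp(O(\log^3n))$ positive instances with at most $n$ vertices, up to isomorphism. Graphs of
bounded degree have canonical forms computable in polynomial time~\cite{BL}. Hence both problems reduce to
languages with quasipolynomially many words of each length. Mahaney's theorem~\cite{Mahaney} extends to such
languages: if one is \cNP-hard, then \cNP\ has quasipolynomial algorithms~\cite{OW,BH}.\qed
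\end{proof}

\subsection{Overview of the Main Steps}

We first encode a formula with about $m^2$ clauses by a few equations for $m\times m$ matrices. These are
merged into one bilinear system for a banded matrix $J$ and a matrix $W$.

Next we take coprime periods $r\approx m$ and $s\approx\sqrt m$, and a graded vector space $V$ of dimension
$O(rs)$ on which a cyclic group acts. A vertex of our digraph is essentially a position on the cycle
together with a vector of $V$. At each position, constantly many generators can be applied. One step
along the cycle changes constantly many coordinates arbitrarily. This last rule erases the commutator of
two generators when they are separated by such changes.

Every regular group of automorphisms defines a Lie bracket on $V$, which is prescribed where it was not
erased. Its unknown part contains an $r$-periodic matrix, holding $J$, and an $s$-periodic matrix, holding
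$W$. The Jacobi identity says that their product is a third array of structure constants. We prescribe this
array on one thin rectangle and leave it free where the product has no meaning for us. The digraph has
$2^{O(rs)}=2^{m^{3/2+o(1)}}$ vertices, and comparing $m^{3/2}$ with $m^2$ gives the exponent $4/3$.

\section{Matrix Equations}\label{sec:matrices}

A \emph{matrix system of order $m$} has unknown $m\times m$ matrices $U_1,U_2,\dots$ and equations of the forms
$U_i+U_j=U_k$, $U_iU_j=U_k$ and $U_i=\text{a given matrix}$. Longer expressions are written by naming each
intermediate result.

\subsection{Encoding Formulas}

The first lemma extracts entrywise products from matrix products by progression-free sets. This device
goes back to~\cite{RS,CW}.

\begin{lemma}\label{lem:system}
Given a 3-CNF formula with $\mu$ clauses, we can construct in polynomial time a matrix system with
$O(\log^2\mu)$ equations which is solvable if and only if the formula is satisfiable. Its order is
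$m=s^2/8\le\mu^{1/2+o(1)}$, where $s\ge16$ is a power of two.
\end{lemma}

\begin{proof}
Behrend's construction~\cite{Behrend} gives a set $\calS\subseteq[0,m/2)$ of size $m^{1-o(1)}$ without three-term
arithmetic progressions. We may assume that $|\calS|$ is a power of two. Choose $s$ minimal with
$m|\calS|\ge3\mu$. We index rows and columns by $\Z_m$, and call the elements of $\Z_m\times\calS$ \emph{cells}.

\emph{Entrywise products.} Let $U\odot U'$ be the entrywise product on the cells, and zero elsewhere. We compute
it with $O(\log m)$ operations. First we clear the columns outside $\calS$ by right multiplication. We can shift
every row $i$ cyclically by $i$ places in $\log_2m$ steps $U\mapsto E_0U+E_1UE$. Here the diagonal matrices $E_0$
and $E_1$ select the rows according to one bit of $i$, and $E$ is the shift by the value of this bit. Inverse shifts
and shifts of columns are similar. So we can compute the matrices with
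$$\tilde U(i,i+\sigma)=U(i,\sigma)\quad\text{and}\quad\tilde U'(i+\sigma,i+2\sigma)=U'(i,\sigma)
\qquad\text{for }\sigma\in\calS,$$
and zeros elsewhere. In $\calS$, the congruence $\sigma'+\sigma''\equiv2\sigma\pmod m$ forces
$\sigma'=\sigma''=\sigma$. Hence $(\tilde U\tilde U')(i,i+2\sigma)=U(i,\sigma)U'(i,\sigma)$. We shift the rows back.
One more right multiplication moves column $2\sigma$ to column $\sigma$ and clears the other columns.

\emph{Permutations.} Identify the cells with binary strings, some bits describing the row and the others the column.
By the Bene\v{s} network~\cite{Benes}, every permutation of the cells is a product of $O(\log m)$ stages, each swapping
some pairs that differ in one fixed bit. A stage is $U\mapsto E\odot U+E'\odot U'$, where $E$ and $E'$ are given
0-1 matrices and $U'$ is $U$ with this bit flipped. The matrix $U'$ is the product of $U$ and a permutation matrix. So
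any permutation of the cells costs $O(\log^2m)$ operations.

\emph{The formula.} Repeating literals, assume that each clause has exactly three. Give each occurrence of a literal
its own cell. Let $\pi$ cyclically permute the occurrences of each variable, and let $\rho$ cyclically permute the
cells of each clause. The equations $U\odot U=U$ and $\pi(U)=U$ say that $U$ stores a truth assignment. For suitable
given $E$ and $E'$, the matrix $U'=E+E'\odot U$ is the indicator of the false literals. We add the equation
$U'\odot\rho(U')\odot\rho^2(U')=0$.\qed
\end{proof}

\subsection{One Banded Unknown}

We now put the system into the shape that our digraph can express. The encoding of ring operations by
incidences is the classical one of von Staudt.

\begin{lemma}\label{lem:band}
Given a matrix system of order $m=s^2/8$ with $g$ equations, we can construct in polynomial time an odd number
$r=O(gm)$ with $r\ge2m+2s$, two $r\times r$ matrices $M_1,M_2$ and two $r\times2m$ matrices $N_1,N_2$ with the
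following properties. Consider the equations
\begin{equation}\label{eq:band}
(M_1+J)W=N_1,\qquad M_2W=N_2.
\end{equation}
\begin{enumerate}
\item[(a)] If the system is solvable, then (\ref{eq:band}) has a solution in which $J(i,k)\ne0$ implies
$k\le i<k+2m\le r-s$.
\item[(b)] Let $J(i,k)\ne0$ imply $k\le i<k+2m$. If (\ref{eq:band}) holds, except possibly in the first $2m$ rows of
its first equation, then the system is solvable.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\times2m$ matrices, write $K\preceq K'$ if $K=EK'$ for some $E$. We replace $U_i$ by two unknown $m\times2m$
matrices $K_i$ and $K_i'$. The conditions
$$K_i\preceq(I\mid0),\qquad K_i'\preceq(0\mid I),\qquad K_i+K_i'\preceq(I\mid I)$$
say exactly that $K_i=(U_i\mid0)$ and $K_i'=(0\mid U_i)$ for some $U_i$. Sums and constants become linear equations
for the $K_i$. The equation $U_iU_j=U_k$ becomes $K_i+K_k'\preceq(I\mid0)+K_j'$.

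Divide the rows of $W$ into blocks of $m$ rows, and number the $O(g)$ conditions $K\preceq K'$ by $f=0,1,\dots$. We
reserve the blocks $3f$, $3f+1$ and $3f+2$ for condition $f$, and store the matrices $K_i$ and $K_i'$ in later blocks.
The equation $M_2W=N_2$ lists all the linear equations above. For each $f$, it also states that the blocks $3f$ and
$3f+2$ are zero and that the block $3f+1$ equals $K'$. We choose the block $3f+2$ of rows of $M_1$ and $N_1$ so that
the first equation says there that $JW$ equals $K$. All remaining rows of the four matrices are zero. We take $r$
large enough for all these rows, with at least $2m+2s$ rows to spare.

For (a), put the matrix $E$ witnessing condition $f$ into the block $(3f+2,3f+1)$ of $J$, and put zeros elsewhere. For
(b), the rows of $J$ in the block $3f+2$ are supported in the columns of the blocks $3f$, $3f+1$ and $3f+2$. Two of
these blocks of $W$ are zero, so $K\preceq K'$.\qed
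\end{proof}

\section{The Colored Digraph}\label{sec:digraph}

Fix the output of Lemmas~\ref{lem:system} and~\ref{lem:band}. The numbers $r$ and $s$ are coprime. We put
$$\ell=rs,\qquad L=4\ell,\qquad\delta=\tfrac32\ell-s.$$
A matrix indexed by $\Z_L\times\Z_L$ is \emph{$k$-periodic} if adding $k$ to both indices does not change its entries.
The \emph{strip} consists of the pairs $(i,l)$ with $l-i\in(\ell/2,\ell)$ modulo $L$. Let $R_j=[jr,(j+1)r)$.

For $\nu\in\{1,2\}$, let $P^0_\nu$ be the block diagonal matrix with $M_\nu$ in each block $R_j\times R_j$. An
$r\times2m$ matrix has $s^2/4$ columns. We cut it into $s/4$ \emph{slabs} of $s$ columns, numbered by
$j=2,\dots,s/4+1$, and the \emph{place} of slab $j$ is $R_j\times[\ell-s,\ell)$. Since $s\ge16$ and $r\ge2s$, every pair
$(k,l)$ in a place satisfies
\begin{equation}\label{eq:place}
0\le k<\ell/2\qquad\text{and}\qquad\ell/2+r<l-k<\ell-r.
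\end{equation}
Let $D_\nu$ be the $\ell$-periodic matrix that has the slabs of $N_\nu$ in their places, and no other nonzero entries
in the columns $[0,\ell)$.

\subsection{Registers}

The space $V$ is the direct sum of the following \emph{registers}. The subscripts of the basis vectors are taken modulo
the period.

\begin{center}
\begin{tabular}{|c|c|c|c||c|c|c|c|}
\hline
Register&Basis&Period&Weight&Register&Basis&Period&Weight\\
\hline
$A$&$a_j$&$r$&$(1,0,0,0)$&$Z^-$&$z^-_h$&$s$&$(1,1,1,-1)$\\
$B$&$b^1_i,\ b^2_i$&$L$&$(0,1,0,0)$&$X$&$x_k$&$L$&$(1,1,0,0)$\\
$C$&$c_l$&$L$&$(0,0,1,0)$&$Y$&$y^1_h,\ y^2_h$&$\ell$&$(0,1,1,0)$\\
$C^+$&$c^+_l$&$L$&$(0,0,1,1)$&$Y^+$&$y^+_h$&$\ell$&$(0,1,1,1)$\\
$X^-$&$x^-_k$&$L$&$(1,1,0,-1)$&$Z$&$z_h$&$s$&$(1,1,1,0)$\\
$Y^-$&$y^{1-}_h,\ y^{2-}_h$&$\ell$&$(0,1,1,-1)$&&&&\\
\hline
\end{tabular}
\end{center}

The registers $X$, $Y$, $Y^+$ and $Z$ are \emph{free}, and their basis vectors are called \emph{wires}. The other
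registers and their basis vectors are \emph{rigid}. Let $\Omega$ consist of the eleven weights above and $(0,0,0,1)$.

\heading{The Group $Q$.} Let $t$ be the linear map that increases each subscript by one. Let $e$ be the linear map
$$c_l\mapsto c_l^+,\qquad x^-_k\mapsto x_k,\qquad y^{1-}_h\mapsto y^1_h,\qquad
y^{2-}_h\mapsto y^2_h\mapsto y^+_h,\qquad z^-_h\mapsto z_h,$$
which sends all other basis vectors to zero. It adds $(0,0,0,1)$ to weights. Put $\eta=\exp e=1+e+e^2/2$. The group
$T=(\F^*)^4$ acts on $V$: an element $(\xi_1,\dots,\xi_4)$ multiplies the register of weight $\chi$ by
$\prod_i\xi_i^{\chi_i}$. Let $\tau_i\in T$ have $2$ in coordinate $i$ and $1$ elsewhere. Then $\tau_4\eta\tau_4^{-1}=\eta^2$,
and the group
$$Q=\langle t\rangle\times(\langle\eta\rangle\rtimes T)$$
of order $L\cdot5\cdot4^4$ acts on $V$. The \emph{position} of $q=t^p\eta^\lambda\tau$ is $p\in\Z_L$.

\heading{The Known Bracket.} We define an alternating bilinear map $\{\,,\}$ on $V$ by
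$$\{a_j,b^\nu_i\}=\sum_{k\in\Z_L}P^0_\nu(i-j,k-j)\,x_k,\qquad
\{b^\nu_i,c_l\}=\sum_{h\in\Z_\ell}D_\nu(i-h,l-h)\,y^1_h,$$
and, for $\kappa\in\{1,2\}$, by $\{a_j,y^{\kappa-}_h\}=z^-_h$ whenever $j\equiv h\pmod r$. It vanishes on all other pairs
of basis vectors. This bracket is preserved by $t$ and $T$. All its values and all wires are central, so it makes $V$ a
Lie algebra $V_0$ of class two. The corresponding group operation is $v\circ u=v+u+\frac12\{v,u\}$.

\subsection{Generators, Segments and Arcs}

The \emph{generators} are the following twelve rigid vectors and six wires:
\begin{gather*}
a_s,\quad b^1_0,\quad b^2_0,\quad b^2_{L/2},\quad c_0,\quad c^+_0,\quad c^+_\delta,\quad x^-_0,\quad x^-_{-2m},\quad
y^{1-}_0,\quad y^{2-}_{\ell/2},\quad z^-_0,\\
x_0,\quad x_{-2m},\quad y^1_0,\quad y^2_{\ell/2},\quad y^+_{\ell/2},\quad z_0.
\end{gather*}
Let $F$ be the span of the six wires. Both $F$ and the span of all generators are invariant under $e$ and $T$.

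A basis vector \emph{occurs} at the position $p$ if it equals $t^pu$ for a generator $u$. For instance, $a_j$ occurs at
the positions congruent to $j-s$ modulo $r$, the vector $b^2_i$ at $i$ and $i+2\ell$, and $c^+_l$ at $l$ and $l-\delta$.
If $p$ and $p'$ are consecutive occurrences of a wire, then $[p,p')$ is a \emph{segment} of this wire. The segments are
as follows:
\begin{itemize}
\item The wire $x_k$ has the \emph{short} segment $[k,k+2m)$ and the \emph{long} segment $[k+2m,k+L)$.
\item The wire $y^1_h$ has $[h,h+\ell)$ and its translates by multiples of $\ell$.
\item The wires $y^2_h$ and $y^+_h$ have $[h-\ell/2,h+\ell/2)$ and its translates by multiples of $\ell$.
\item The wire $z_h$ has $[h,h+s)$ and its translates by multiples of $s$.
\end{itemize}
Every basis vector of $X^-$ occurs in the long segment of $x_k$. Likewise, all of $Y^-$ occurs in each segment of a wire
of $Y$ or $Y^+$, and all of $Z^-$ in each segment of a wire of $Z$. For this reason we call all segments except the short
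ones \emph{full}.

The digraph $\vec G$ has the vertex set $Q\times V$ and arcs of 24 colors:
\begin{align*}
(q,v)&\to(qg,v)&&\text{of color $g$, for $g\in\{\eta,\tau_1,\tau_2,\tau_3,\tau_4\}$},\\
(q,v)&\to(q,v\circ qu)&&\text{of color $u$, for each generator $u$},\\
(q,v)&\to(qt,v+qtf)&&\text{of color $t$, for all $f\in F$}.
\end{align*}
Every color except $t$ is a permutation of the vertices. The arcs of color $t$ entering a position change arbitrarily the
coordinates of those wires that start a new segment there. They keep all other coordinates.

\begin{lemma}\label{lem:basic}
The digraph $\vec G$ has the following properties.
\begin{enumerate}
\item[(a)] It is strongly connected, has no loops and no parallel or opposite arcs, and all in-degrees and out-degrees
equal $5^6+23$.
\item[(b)] The group $T$ acts on it by the automorphisms $(q,v)\mapsto(\tau q,\tau v)$.
\item[(c)] The stabilizer of a vertex in $\Aut(\vec G)$ is a 5-group.
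\item[(d)] There is no color-preserving isomorphism between $\vec G$ and its reverse.
\end{enumerate}
\end{lemma}

\begin{proof}
Every basis vector occurs somewhere, which gives strong connectivity. The rest of (a) and the claim (b) are immediate
from the definition.

(c) Let an automorphism of order prime to 5 fix a vertex. It fixes the out-neighbors in all colors other than $t$. The
out-neighbors in color $t$ form an orbit of the group isomorphic to $F$ that is generated by the six wire colors. The
automorphism commutes with this group, so it acts on the orbit as a translation, and hence trivially. By strong
connectivity, it is the identity.

(d) The relation $\tau_4\eta\tau_4^{-1}=\eta^2$ holds for walks from every vertex. In the reverse digraph it would read
$\tau_4^{-1}\eta^{-1}\tau_4=\eta^{-2}$, but the left side equals $\eta^{-3}$.\qed
\end{proof}

\section{From a Solution to a Regular Group}\label{sec:complete}

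In this section, we complete the known bracket to a Lie algebra and show that $\vec G$ cannot see the difference.

\begin{proposition}\label{prop:complete}
If the matrix system is solvable, then $\Aut(\vec G)$ has a regular subgroup.
\end{proposition}

\subsection{Completing the Bracket}

Take $J$ and $W$ from Lemma~\ref{lem:band}a. Let $P_1$ be block diagonal with the blocks $M_1+J$, and let $P_2=P^0_2$. Let
$\Theta$ be the $s$-periodic matrix that has the slabs of $W$ in their places, and no other nonzero entries in the columns
$[\ell-s,\ell)$. The product $P_\nu\Theta$ is $\ell$-periodic. By~(\ref{eq:band}), it agrees with $D_\nu$ in the columns
$[\ell-s,\ell)$. By~(\ref{eq:place}), the matrices $\Theta$, $P_\nu\Theta$ and $D_\nu$ vanish outside the strip.

We split the product into two $\ell$-periodic matrices,
\begin{equation}\label{eq:jacobi}
P_\nu\Theta=U^1_\nu+U^2_\nu.
\end{equation}
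Here $U^2_\nu$ keeps the entries in $[0,\ell)\times[0,\ell-s)$ and in its translates by multiples of $(\ell,\ell)$, and
$U^1_\nu$ keeps all other entries. Then $U^1_\nu=D_\nu$ on $[0,\ell)\times[0,\ell)$. Up to these translations,
$U^2_\nu(i,l)\ne0$ implies $0\le i<\ell/2<l<\ell-s$.

We define an alternating bracket on $V$ by
\begin{align*}
[a_j,b^\nu_i]&=\sum_{k\in\Z_L}P_\nu(i-j,k-j)\,x_k,&
[x_k,c_l]&=\sum_{h\in\Z_s}\Theta(k-h,l-h)\,z_h,\\
[b^\nu_i,c_l]&=\sum_{\kappa=1}^2\sum_{h\in\Z_\ell}U^\kappa_\nu(i-h,l-h)\,y^\kappa_h,&
[x^-_k,c^+_l]&=-[x_k,c_l],\\
[b^\nu_i,c^+_l]&=e[b^\nu_i,c_l],&
[a_j,y^{\kappa-}_h]&=\{a_j,y^{\kappa-}_h\},\\
[a_j,y^\kappa_h]&=e\{a_j,y^{\kappa-}_h\},
\end{align*}
and by zero on all other pairs of basis vectors.

\begin{lemma}\label{lem:lie}
This bracket makes $V$ a Lie algebra of class at most three, on which $Q$ acts by automorphisms.
\end{lemma}

\begin{proof}
The bracket adds weights and is preserved by $t$. Three weights of registers add up to the weight of a register only for
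$A$, $B$ and $C$, and four never do. So the only Jacobi identity to check is
$[[a_j,b^\nu_i],c_l]=[a_j,[b^\nu_i,c_l]]$. Compare the coefficients of $z_h$. As $r$ and $s$ are coprime, a power of $t$
moves $a_j$ and $z_h$ to $a_0$ and $z_0$ simultaneously. For these, the identity is~(\ref{eq:jacobi}).

For weight reasons, the rule $e[u,u']=[eu,u']+[u,eu']$ has to be checked only on $B\times C$, $A\times Y^-$ and
$X^-\times C$. There it holds by definition. Since $e^3=0$ and the characteristic is 5, the map $\eta$ is an
automorphism.\qed
\end{proof}

For an interval $I$ of positions, let $S_I$ be the span of the basis vectors occurring in $I$. For a wire $w$, let
$\omega_w(u,u')$ be the coefficient of $w$ in $[u,u']-\{u,u'\}$. The next lemma says that the two brackets agree within
segments.

\begin{lemma}\label{lem:local}
Let $I$ be a segment of a wire $w$.
\begin{enumerate}
\item[(a)] If $w\notin Z$, then $\omega_w$ vanishes on $S_I\times S_I$.
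\item[(b)] If $w\in Z$, then brackets of two or three vectors of $S_I$ have no component in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We use the symmetry $t$ to normalize one subscript. For $w=x_k$, the only nonzero values are the entries of $J$,
taken on pairs $a_0,b^1_i$. For a nonzero entry we have $i\in[k,k+2m)\subseteq[jr,(j+1)r-s)$ for some $j$. So $b^1_i$ occurs
only in the short segment, and $a_0$ does not occur there.

For $w=y^1_0$, the values are the entries of $U^1_\nu-D_\nu$, taken on pairs $b^\nu_i,c_l$. They vanish if $i$ and $l$ lie in one
segment. If $i+2\ell$ and $l$ lie in one segment, then $(i,l)$ is outside the strip, so they vanish as well.

For $w=y^2_0$ and $w=y^+_0$, the values are the entries of $U^2_\nu$, taken on pairs $b^\nu_i,c_l$ and $b^\nu_i,c^+_l$. For a
nonzero entry we may assume $0\le i<\ell/2<l<\ell-s$. Then $b^\nu_i$ occurs only in the segments $[-\ell/2,\ell/2)$ and
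$[3\ell/2,5\ell/2)$. The vectors $c_l$ and $c^+_l$ occur only at $l\in(\ell/2,\ell)$ and $l-\delta\in(-\ell,-\ell/2)$, so in
neither of these.

(b) Any two positions of $I$ differ by less than $s$. If $x_k$ or $x^-_k$ occurs in $I$ together with $c_l$ or $c^+_l$, then
$l-k$ lies in $(-s,2m+s)$ or in $\delta+(-s,2m+s)$. So $(k,l)$ is outside the strip and the bracket is zero. If $a_j$ occurs at
$p$ and $y^\kappa_h$ at $p'$, then $j-h\equiv p+s-p'\not\equiv0\pmod r$, because $r$ divides $\ell/2$ and $r\ge2s$. So their
bracket is zero too. This covers all pairs with a bracket in $Z$.

If $b^\nu_i$ and $c_l$ occur in $I$, then $l-i$ is within $s$ of $0$ or of $2\ell$, so $[b^\nu_i,c_l]=0$. By the Jacobi identity,
all brackets of three vectors of $S_I$ vanish.\qed
\end{proof}

\subsection{Identifying the Digraph}

\begin{proof}[Proposition~\ref{prop:complete}]
Let $\Gamma=(V,*)\rtimes Q$, where $*$ is the group operation of the Lie algebra of Lemma~\ref{lem:lie}. We write $(q,v)$ for
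the element $vq$. Let $\vec G'$ be the colored Cayley digraph of $\Gamma$ given by $\eta$, the $\tau_i$, the generators and the
set $tF$. Its arcs are
$$(q,v)\to(qg,v),\qquad(q,v)\to(q,v*qu),\qquad(q,v)\to(qt,v*qtf).$$
We change the coordinates of $\vec G'$ in two rounds so that it becomes $\vec G$. The rigid coordinates already behave in the
same way in both digraphs.

\emph{Round 1: The wires outside $Z$.} Modulo $Z$, we have $v*u=v+u+\frac12[v,u]$ and all wires are central. Let $w\notin Z$ be
a wire, and let $\pi_I$ be the coordinate projection onto $S_I$. At the positions of a segment $I$ of $w$, we subtract
$\frac12\omega_w(v,\pi_Iv)$ from the coordinate of $w$. This term depends only on the coordinates in $A$, $B$, $C$ and $C^+$.

An arc of a generator color $u$ at a position in $I$ changes these coordinates by $qu\in S_I$. By Lemma~\ref{lem:local}a, it
changes the subtracted term by $\frac12\omega_w(v,qu)$. This is exactly the difference between $v*qu$ and $v\circ qu$ in the
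coordinate of $w$. Other arcs do not change the term, except for the arcs of color $t$ entering a new segment of $w$. Along
those, the coordinate of $w$ is arbitrary in both digraphs. So after this round, the two digraphs coincide when the coordinates
in $Z$ are forgotten.

\emph{Round 2: The wires of $Z$.} Let $w\in Z$ be a wire and $I$ one of its segments. Take the common quotient digraph, keeping
its loops, and restrict it to the positions in $I$. Since $Z$ is central, each arc of this restriction changes the coordinate
of $w$ by a definite amount in $\vec G$ and by a definite amount in $\vec G'$.

Consider a closed walk, in which arcs may be traversed backwards. In $\vec G'$, it multiplies $v$ by a product
$u_1*\cdots*u_k\in Z$, where each $u_i\in S_I$ is of the form $\pm qu$ or $\pm qtf$. By Lemma~\ref{lem:local}b and the
Baker--Campbell--Hausdorff formula, the coefficient of $w$ in this product is the sum of its coefficients in the $u_i$. The
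steps $\pm qtf$ contribute nothing, because $w$ does not start a new segment inside $I$. So the total is the same as in
$\vec G$.

The two assignments of amounts thus agree on closed walks, and their difference is the coboundary of a function on the
vertices of the restriction. We subtract this function from the coordinate of $w$, for every $w$ and $I$. Between two segments
the coordinate of $w$ is again arbitrary in both digraphs. Hence $\vec G'\cong\vec G$.\qed
\end{proof}

\section{From a Regular Group to a Solution}\label{sec:sound}

For the converse, we have to handle an arbitrary regular subgroup. We do not compute $\Aut(\vec G)$. Instead we use the weights to
show that every regular subgroup has the shape of the group from Section~\ref{sec:complete}.

\begin{proposition}\label{prop:sound}
If $\Aut(\vec G)$ has a regular subgroup, then the matrix system is solvable.
\end{proposition}

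\subsection{The Lie Algebra of a Regular Group}

Let $\Gamma$ be a regular subgroup. We identify it with the vertex set, using $v_0=(1,0)$ as the identity. Let $\hat t=(t,0)$,
$\hat\eta=(\eta,0)$ and $\hat u=(1,u)$ for a generator $u$. Right multiplication by $\hat\eta$ or $\hat u$ follows the arc of
that color. Right multiplication by $\hat t$ follows \emph{some} arc of color $t$, and this choice is what we do not know.

The set $O=T\times\{0\}$ is a component of the subgraph formed by the colors $\tau_i$, so it is a subgroup of $\Gamma$. By
Lemma~\ref{lem:basic}c, the stabilizer of the set $O$ in $\Aut(\vec G)$ has order $4^4$ times a power of 5. Both $O$ and the group
$T$ of Lemma~\ref{lem:basic}b are Sylow 2-subgroups of this stabilizer. After replacing $\Gamma$ by a conjugate, we may assume that
$T\le\Gamma$. Conjugation by $\tau\in T$ is then the map
\begin{equation}\label{eq:conj}
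(q,v)\mapsto(\tau q\tau^{-1},\tau v).
\end{equation}
In particular, $\hat t$ commutes with $T$. The elements $\hat u$ and $\hat\eta$ have order 5, and $T$ raises them to powers according
to their weights, the weight of $\hat\eta$ being $(0,0,0,1)$.

Let $\bar V$ be the quotient of $V_0$ by the free registers. The group $Q$ acts on $\bar V$ by automorphisms. When we forget the
wires, each color of $\vec G$ becomes right multiplication by one element of $(\bar V,\circ)\rtimes Q$. So forgetting the wires is a
surjective homomorphism
\begin{equation}\label{eq:rigid}
\Gamma\to(\bar V,\circ)\rtimes Q.
\end{equation}
In particular, $\Pi=\langle\eta\rangle\times V$ is a normal 5-subgroup of $\Gamma$.

\begin{lemma}\label{lem:weights}
The group $\Pi$ has class at most three. The corresponding Lie ring $\p$ is an algebra over $\F$, and it is isomorphic to
$V\oplus\F e$ as a $T$-module, where $e$ has the weight $(0,0,0,1)$.
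\end{lemma}

\begin{proof}
The element $\hat t^L$ lies in $\Pi$ and commutes with $T$, so it is trivial by~(\ref{eq:conj}). Let $\Pi'\le\Pi$ be generated by the
conjugates of $\hat\eta$ and of all $\hat u$ under the powers of $\hat t$. It is normalized by $\hat t$ and $T$, and together with them
it generates $\Gamma$. So its index is at most $L|T|$, and $\Pi'=\Pi$. Hence the associated Lie ring $\mathfrak g$ of $\Pi$ is an
algebra over $\F$, generated by eigenvectors of $T$ with weights in $\Omega$.

The weights of $\mathfrak g$ are characters of $T$, so they are defined modulo 4. By~(\ref{eq:conj}) and coprime action, every subgroup of
$T$ has equally many fixed points in $\mathfrak g$ and in $V\oplus\F e$. By M\"obius inversion, the two modules have equally many weights
with any given kernel, counted with multiplicity. A character $\chi\in\Omega$ shares its kernel only with $-\chi$. So all weights of
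$\mathfrak g$ lie in $\Omega\cup-\Omega$, and the multiplicities of $\chi$ and $-\chi$ add up to the dimension of $V\oplus\F e$ in weight
$\chi$.

A sum of two elements of $\Omega$ has its first three coordinates in $\{0,1,2\}$, and they are all zero only for the sum $(0,0,0,2)$. So it
is not congruent modulo 4 to an element of $-\Omega$. If it is congruent to an element of $\Omega$, then it is equal to it in $\Z^4$. By
induction, each weight of the $i$-th factor of $\mathfrak g$ lies in $\Omega$ and is a sum of $i$ elements of $\Omega$ in $\Z^4$. The four
coordinates of every element of $\Omega$ add up to 1, 2 or 3. Therefore the class is at most three, and the multiplicities are as claimed.

The Lazard correspondence now applies. The ring $\p$ is generated by elements of order 5, so it is an algebra over $\F$. As a $T$-module it
is semisimple, with the same composition factors as $\mathfrak g$.\qed
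\end{proof}

The last proof also shows that $\p$ is graded by $\Omega\subseteq\Z^4$. The homomorphism~(\ref{eq:rigid}) induces a surjection of Lie
algebras $\p\to\bar V\oplus\F e$, which is compatible with $T$ and $t$, and in whose target $[e,u]=eu$. By dimensions, it is bijective on the
weight spaces of the rigid registers and of $e$. We use it to identify these spaces. So $e$ stands for $\hat\eta\in\p$, it commutes with
$\hat t$, and every rigid basis vector $u$ has a unique preimage $\hat u\in\p$ of its weight. Conjugation by $\hat t$ shifts the subscripts of
these preimages. Brackets that land in rigid registers are the known ones.

\subsection{Reading the Wires}

Inside a segment, the unknown choice made by $\hat t$ has no effect on the wire. For a wire $w$, let $V_w$ be the quotient of $V_0$ by all other
wires. For a segment $I$ of $w$, let $\p_I$ be the subalgebra of $\p$ generated by the elements $(\ad e)^j\hat u$, where $j\ge0$ and $u$ is a
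rigid basis vector occurring in $I$.

\begin{lemma}\label{lem:read}
There is a homomorphism of Lie algebras $\p_I\to V_w$ that sends each $(\ad e)^j\hat u$ to the image of $e^ju$.
\end{lemma}

\begin{proof}
The group corresponding to $\p_I$ is generated by the elements $\hat\eta^\lambda\hat u\hat\eta^{-\lambda}=\exp(\lambda\ad e)\hat u$ with
$\lambda\in\F$. Let $p_0$ be the first position of $I$. We let an element $g$ of this group act on the vertices $(t^{p_0},v)$ as right
multiplication by $\hat t^{-p_0}g\hat t^{p_0}$.

Let $u=t^pu_0$, where $p\in I$ and $u_0$ is a generator. Then $\hat\eta^\lambda\hat u\hat\eta^{-\lambda}$ acts by the walk
$$\hat t^{\,p-p_0}\;\hat\eta^\lambda\;\hat u_0\;\hat\eta^{-\lambda}\;\hat t^{\,p_0-p},$$
which stays in $I$. Its arcs of color $t$ change neither the rigid coordinates nor the coordinate of $w$. So the image of $v$ in $V_w$ is
multiplied from the right by $\eta^\lambda u$. The action therefore descends to an action on $(V_w,\circ)$ by right multiplications, and this
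defines a homomorphism of groups. By the Lazard correspondence, it is a homomorphism of Lie algebras. It sends $\exp(\lambda\ad e)\hat u$ to
$\exp(\lambda e)u$ for every $\lambda$. Both sides are polynomials of degree at most two in $\lambda$, and we compare their coefficients.\qed
\end{proof}

We define the elements of $\p$ that correspond to the wires by
$$\hat x_k=[e,\hat x^-_k],\qquad\hat y^\kappa_h=[e,\hat y^{\kappa-}_h],\qquad\hat y^+_h=[e,\hat y^2_h],\qquad\hat z_h=[e,\hat z^-_h].$$
Let $I$ be a full segment of a wire $w$. Then $\p_I$ contains $\hat w'$ for all wires $w'$ of the same register. The homomorphism of
Lemma~\ref{lem:read} sends $\hat w$ to $w$ and all the other $\hat w'$ to zero. Every wire has a full segment, so these elements are linearly
independent. By Lemma~\ref{lem:weights}, they form a basis of their weight space. Moreover, the homomorphism reads off the coefficient of
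$\hat w$ on this space. Applying this to the wires of $Y^+$ gives $[e,\hat y^1_h]=0$, because $e^2y^{1-}_h=0$.

We may now drop the hats. The algebra $\p$ is $V\oplus\F e$ with some graded bracket, which is preserved by $t$ and for which $\ad e$ is the
map $e$ on $V$. Lemma~\ref{lem:read} gives:

\begin{corollary}\label{cor:read}
If rigid basis vectors $u$ and $u'$ occur in one full segment of a wire $w$, then $w$ has the same coefficient in $[u,u']$ and in
$\{u,u'\}$.\qed
\end{corollary}

\subsection{Extracting the Solution}

\begin{proof}[Proposition~\ref{prop:sound}]
We define matrices by the structure constants of $\p$:
\begin{itemize}
\item $P_\nu(i,k)$ is the coefficient of $x_k$ in $[a_0,b^\nu_i]$,
\item $\Theta(k,l)$ is the coefficient of $z_0$ in $[x_k,c_l]$,
\item $U^\kappa_\nu(i,l)$ is the coefficient of $y^\kappa_0$ in $[b^\nu_i,c_l]$.
\end{itemize}
Since $t^r$ fixes $a_0$, the matrices $P_\nu$ are $r$-periodic.

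The weights give $[e,A]=[e,B]=[A,C]=0$. Hence $[a_0,y^\kappa_h]=e[a_0,y^{\kappa-}_h]$, and the inner bracket is the known one since $Z^-$ is
rigid. So the coefficient of $z_0$ in $[a_0,y^\kappa_h]$ is $1$ if $h\equiv0\pmod\ell$, and $0$ otherwise. The Jacobi identity
$[[a_0,b^\nu_i],c_l]=[a_0,[b^\nu_i,c_l]]$ thus gives $P_\nu\Theta=U^1_\nu+U^2_\nu$.

We apply Corollary~\ref{cor:read} three times.
\begin{enumerate}
\item The long segment of $x_k$ contains an occurrence of $a_0$, of every $b^2_i$, and of every $b^1_i$ with $i\notin[k,k+2m)$. So
$P_2=P_2^0$, and $P_1(i,k)=P^0_1(i,k)$ unless $i\in[k,k+2m)$.
\item The segment $[0,\ell)$ of $y^1_0$ gives $U^1_\nu=D_\nu$ on $[0,\ell)\times[0,\ell)$.
\item Let $i\in[0,\ell/2)$ and $l\in[\ell-s,\ell)$. The segment $[-\ell/2,\ell/2)$ of $y^+_0$ contains $i$ and $l-\delta$, so $b^\nu_i$ and
$c^+_l$ occur in it. The coefficient of $y^+_0$ in $[b^\nu_i,c^+_l]=e[b^\nu_i,c_l]$ is $U^2_\nu(i,l)$, while $\{b^\nu_i,c^+_l\}=0$. So
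$U^2_\nu(i,l)=0$.
\end{enumerate}
Consequently $P_\nu\Theta=D_\nu$ on $[0,\ell/2)\times[\ell-s,\ell)$, and this rectangle contains the places of all slabs.

Let $W$ be the matrix whose slabs are the entries of $\Theta$ in these places. Let $J$ be the block $R_0\times R_0$ of $P_1-P_1^0$. Then
$J(i,k)\ne0$ implies $k\le i<k+2m$, and $M_2W=N_2$. For $2m\le i<r$, the row $jr+i$ of $P_1$ is supported in the columns $R_j$, where it equals
the row $i$ of $M_1+J$. So $(M_1+J)W=N_1$ holds outside the first $2m$ rows. By Lemma~\ref{lem:band}b, the matrix system is solvable.\qed
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

It remains to replace the colors and the directions by a simple graph with a prescribed valency.

\heading{Removing the Colors.} Let $\Delta=5^6+23$ and $k=d+3-6\Delta$. If 5 divides $k$, we add to $\vec G$ the redundant color
$(q,v)\to(q\eta^2,v)$, increase $\Delta$ by one and recompute $k$. This changes neither $\Aut(\vec G)$ nor the remaining claims of
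Lemma~\ref{lem:basic}. Now $5\nmid k$, and $d\ge300\,000$ gives $k>12\Delta+6$.

We number the colors by $i=1,2,\dots$ and put $E_i=\{0,1,i+2\}\subseteq\Z_k$. The graph $G$ has the vertex set $V(\vec G)\times\Z_k$. On each
\emph{fiber} $\{v\}\times\Z_k$ we place the complement of the cycle $0,1,\dots,k-1$. For each arc $v\to v'$ of color $i$, we join $(v,x)$ to
$(v',x')$ whenever $x'-x\in E_i$. The graph $G$ is simple, connected and regular of degree $k-3+6\Delta=d$.

\begin{lemma}\label{lem:uncolor}
We have $\Aut(G)=\Aut(\vec G)\times\Z_k$.
\end{lemma}

\begin{proof}
The product clearly acts on $G$. An edge inside a fiber lies in at least $k-6$ triangles, and any other edge in at most $12\Delta$. So every
automorphism permutes the fibers, and it maps the fiber of $v$ by $x\mapsto\pm x+\gamma_v$ for some $\gamma_v$.

The edges between two adjacent fibers are invariant under adding $(1,1)$ to $(x,x')$. If the two signs were different, the image of this edge
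set would also be invariant under adding $(1,-1)$, and so under adding $(0,2)$. This is impossible, since each vertex has only three neighbors
in the other fiber. By connectivity, the sign is the same on all fibers.

The cyclic gaps of $E_i$ are the three distinct numbers $1$, $i+1$ and $k-i-2$. So no two of the sets $\pm E_i$ are translates of each other,
and none is a nontrivial translate of itself. If the sign is positive, the automorphism therefore induces an automorphism of $\vec G$, and
$\gamma_v$ is constant. If it is negative, it induces an isomorphism of $\vec G$ onto its reverse, contrary to Lemma~\ref{lem:basic}d.\qed
\end{proof}

\begin{proof}[Theorem~\ref{thm:main}]
We have $m\le\mu^{1/2+o(1)}$, $s=\sqrt{8m}$ and $r=O(m\log^2\mu)$. So $\dim V=O(rs)\le\mu^{3/4+o(1)}$, and $G$ is constructed within the stated
time.

Assume (a). By Lemma~\ref{lem:system} and Proposition~\ref{prop:complete}, the digraph $\vec G$ has a regular group $\Gamma$. Then
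$\Gamma\times\Z_k$ is regular on $G$. It reverses no edge between two fibers, because $\vec G$ has no opposite arcs. Inside the fibers, it
reverses one orbit of edges if $k$ is even, and none if $k$ is odd. Since $k$ and $d$ have opposite parities, the quotient is $H_d$. This proves
(c), which implies (b).

Assume (b), and project a regular subgroup of $\Aut(G)$ to $\Aut(\vec G)$ by Lemma~\ref{lem:uncolor}. The image is transitive. Its vertex
stabilizer is the image of the stabilizer of a fiber, which has order $k$. By Lemma~\ref{lem:basic}c and $5\nmid k$, this vertex stabilizer is
trivial. So the image is regular, and (a) follows from Proposition~\ref{prop:sound} and Lemma~\ref{lem:system}.\qed
\end{proof}

\begin{proof}[Corollary~\ref{cor:eth}]
We may assume $\varepsilon<1/3$. Our graphs have $\log n\le\mu^{3/4+o(1)}$. An algorithm with the stated running time would thus decide
satisfiability in time $\exp(\mu^{1-3\varepsilon/4+o(1)})=2^{o(\mu)}$. For the last claim, we first compute $\Aut(G)$ in polynomial
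time~\cite{Luks}, and reject if it is not transitive.\qed
\end{proof}

\begin{proof}[Corollary~\ref{cor:intermediate}]
Lemma~\ref{lem:sparse} and Corollary~\ref{cor:eth} give everything except for the simple target. Take $d$ even, and subdivide every edge of $G$
and of $H_d$ twice. The target becomes the simple planar graph $H$ formed by $d/2$ triangles sharing one vertex. A regular covering of $H_d$ by
$G$ extends to the subdivisions. Conversely, a semiregular group with the quotient $H$ acts regularly on the vertices of degree $d$, so $G$ is a
Cayley graph. By Theorem~\ref{thm:main}, ETH excludes a polynomial-time algorithm for $H$-\rcover.\qed
\end{proof}

\section{Concluding Remarks}\label{sec:conclusions}

We finish with the limits of our construction and the questions they leave open.

\heading{The Exponent.} The register $Y$ has dimension $\Theta(rs)$, since it has to absorb all of the product $P_\nu\Theta$. The two unknown
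factors have about $r^2$ and $rs^2$ usable entries. These numbers are balanced for $r\approx s^2$, which gives the exponent $4/3$. We do not
know whether this exponent is optimal.

\begin{problem}
What is the infimum of the numbers $c$ such that, for every fixed $H$, the problem $H$-\rcover\ can be solved in time $\exp(O((\log n)^c))$?
\end{problem}

\heading{Small Targets.} We made no attempt to minimize the valency. Most of it comes from the $5^6$ arcs of color $t$ and from the removal of
the colors.

\begin{problem}
What is the smallest valency for which Cayley graph recognition is not in \cP\ under ETH? In particular, is the tetravalent case hard?
\end{problem}

\begin{problem}
For which graphs $H$ is $H$-\rcover\ solvable in polynomial time?
\end{problem}

\noindent By Corollary~\ref{cor:intermediate}, the answer cannot be a dichotomy between \cP\ and \cNP-completeness, unless ETH fails.

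\begin{thebibliography}{99}

\bibitem{AFS} J.~Abello, M.~R.~Fellows, and J.~C.~Stillwell. On the complexity and combinatorics of covering finite complexes.
\emph{Australas. J. Combin.}, 4:103--112, 1991.

\bibitem{BL} L.~Babai and E.~M.~Luks. Canonical labeling of graphs. In \emph{STOC 1983}, pages 171--183.

\bibitem{BFGMR} L.~Barri\`ere, P.~Fraigniaud, C.~Gavoille, B.~Mans, and J.~M.~Robson. On recognizing Cayley graphs. In \emph{ESA 2000},
pages 76--87.

\bibitem{Behrend} F.~A.~Behrend. On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Nat. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem{Benes} V.~E.~Bene\v{s}. \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.

\bibitem{BH} H.~Buhrman and S.~Homer. Superpolynomial circuits, almost sparse oracles and the exponential hierarchy. In
\emph{FSTTCS 1992}, pages 116--127.

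\bibitem{CW} D.~Coppersmith and S.~Winograd. Matrix multiplication via arithmetic progressions. \emph{J. Symbolic Comput.}, 9:251--280, 1990.

\bibitem{Dyubina} A.~Dyubina. Instability of the virtual solvability and the property of being virtually torsion-free for quasi-isometric
groups. \emph{Int. Math. Res. Not.}, 2000(21):1097--1101.

\bibitem{EMP} S.~Evdokimov, M.~Muzychuk, and I.~Ponomarenko. A family of permutation groups with exponentially many non-conjugated regular
elementary abelian subgroups. arXiv:1609.08467, 2016.

\bibitem{EP} S.~Evdokimov and I.~Ponomarenko. Circulant graphs: recognizing and isomorphism testing in polynomial time.
\emph{St. Petersburg Math. J.}, 15:813--835, 2004.

\bibitem{FKKN14} J.~Fiala, P.~Klav\'ik, J.~Kratochv\'il, and R.~Nedela. Algorithmic aspects of regular graph covers with applications to planar
graphs. In \emph{ICALP 2014}; arXiv:1402.3774.

\bibitem{FKKN16} J.~Fiala, P.~Klav\'ik, J.~Kratochv\'il, and R.~Nedela. Algorithmic aspects of regular graph covers. arXiv:1609.03013, 2016.

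\bibitem{GT} J.~L.~Gross and T.~W.~Tucker. \emph{Topological Graph Theory}. Wiley, 1987.

\bibitem{Hall} P.~Hall. Finiteness conditions for soluble groups. \emph{Proc. London Math. Soc.} (3), 4:419--436, 1954.

\bibitem{IPZ} R.~Impagliazzo, R.~Paturi, and F.~Zane. Which problems have strongly exponential complexity? \emph{J. Comput. System Sci.},
63:512--530, 2001.

\bibitem{Khukhro} E.~I.~Khukhro. \emph{$p$-Automorphisms of Finite $p$-Groups}. Cambridge University Press, 1998.

\bibitem{Lubiw} A.~Lubiw. Some NP-complete problems similar to graph isomorphism. \emph{SIAM J. Comput.}, 10:11--21, 1981.

\bibitem{Luks} E.~M.~Luks. Isomorphism of graphs of bounded valence can be tested in polynomial time. \emph{J. Comput. System Sci.},
25:42--65, 1982.

\bibitem{Mahaney} S.~R.~Mahaney. Sparse complete sets for NP: solution of a conjecture of Berman and Hartmanis.
\emph{J. Comput. System Sci.}, 25:130--143, 1982.

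\bibitem{NP} R.~Nedela and I.~Ponomarenko. Recognizing and testing isomorphism of Cayley graphs over an abelian group of order $4p$ in
polynomial time. arXiv:1706.06145, 2017.

\bibitem{OW} M.~Ogiwara and O.~Watanabe. On polynomial-time bounded truth-table reducibility of NP sets to sparse sets.
\emph{SIAM J. Comput.}, 20:471--483, 1991.

\bibitem{PX} C.~E.~Praeger and M.-Y.~Xu. A characterization of a class of symmetric graphs of twice prime valency.
\emph{European J. Combin.}, 10:91--102, 1989.

\bibitem{Pyber} L.~Pyber. Enumerating finite groups of given order. \emph{Ann. of Math.}, 137:203--220, 1993.

\bibitem{RS} I.~Z.~Ruzsa and E.~Szemer\'edi. Triple systems with no six points carrying three triangles. In \emph{Combinatorics (Keszthely,
1976)}, pages 939--945. North-Holland, 1978.

\bibitem{Ryabov} G.~Ryabov. On Cayley representations of finite graphs over abelian $p$-groups. arXiv:1903.00407, 2019.

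\bibitem{Sabidussi} G.~Sabidussi. On a class of fixed-point-free graphs. \emph{Proc. Amer. Math. Soc.}, 9:800--804, 1958.

\end{thebibliography}

\end{document}
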